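\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\rb}{\bar\rho}
\newcommand{\level}{\operatorname{level}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\TOP}{\mathrm{TOP}}
\newcommand{\PL}{\mathrm{PL}}

\title{Embeddings of odd-order lens spaces\\ beyond the metastable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the metastable range, the embedding problem for a manifold is decided by the level of the involution on its deleted product. For lens spaces of odd order this involution gives no obstruction there, and the topological problem lies outside that range. We show that a $d$-dimensional lens space, or any spherical space form, of odd order with least prime factor $p$ has topological and piecewise linear embedding dimension $\frac{p}{p-1}d-O(\log d)$. The upper bound comes from a $p$-primary form of the Haefliger--Weber theorem, in which the $p$-fold deleted product determines the embedding dimension to within four. For immersions of lens spaces of order $p$ we also find the logarithmic term, in almost all dimensions.
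\end{abstract}

\section{Main result}\label{main}

The theorems of Haefliger~\cite{Ha} and Weber~\cite{We} turn the problem of embedding a $d$-manifold $M$ in $\R^N$ into a question about the involution on $M\times M-\Delta$, provided $2N\ge3(d+1)$. Gonz\'alez and Landweber~\cite{GL} used this to express the embedding dimension of real projective spaces through their symmetric topological complexity. They also pointed out that lens spaces of odd order behave quite differently. By work of Rees~\cite{Re}, the level of the involution is then at most $d+2$, and these manifolds embed piecewise linearly throughout the metastable range. To our knowledge, the resulting bound of about $3d/2$ has remained the best general upper bound for them, and the growth rate of their topological embedding dimension has been unknown. In this paper we determine that rate, and identify the invariant that takes over from the level.

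Write $E_\TOP(M)$ for the least $N$ admitting a continuous injection $M\to\R^N$, and $I_\TOP(M)$ for the least $N$ admitting a continuous locally injective map. The piecewise linear versions are $E_\PL(M)$ and $I_\PL(M)$. A spherical space form is a quotient $S^d/\pi$ by a free linear action; lens spaces are the case of cyclic $\pi$.

\begin{theorem}\label{A}
Let $M=S^d/\pi$ be a spherical space form with $|\pi|>1$ odd. Let $p$ be the least prime factor of $|\pi|$, and assume $d\ge p$. Then
\[
\frac{pd}{p-1}-2(p+1)(\log_pd+2)\le I_\TOP(M)\le E_\TOP(M)\le E_\PL(M)\le\Big\lceil\frac{pd}{p-1}\Big\rceil+4 .
\]
\end{theorem}

Thus Rees' bound is asymptotically right exactly when $3$ divides $|\pi|$. For $p\ge5$ the embeddings lie a linear distance outside the metastable range, and in general there are no smooth ones in the same dimension (Examples~\ref{ex}).

The upper bound is a case of a general criterion. Let $C_p$ be the cyclic group of order $p$, let $\rho$ be its real regular representation, and write $\rho=\R\oplus\rb$.

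\begin{definition}
Let $\Delta\subset M^p$ be the set of constant $p$-tuples. The $p$-level $\level_p(M)$ is the least $N$ for which there is a $C_p$-equivariant map $M^p-\Delta\to S(N\rb)$.
\end{definition}

For $p=2$ this is the level studied in~\cite{GL}. An injection $f\colon M\to\R^N$ yields such a map: subtract from $(f(x_1),\dots,f(x_p))$ its mean, and normalize. Hence $\level_p(M)\le E_\TOP(M)$, an obstruction that goes back to Wu~\cite{Wu}. We prove a converse.

\begin{theorem}\label{B}
Let $p$ be an odd prime. Let $M$ be a closed connected smooth $d$-manifold with the mod $q$ homology of $S^d$ for every prime $q<p$. Suppose that $N\ge d+2$ and $pN\ge(p+1)d$. If $\level_p(M)\le N$, then $M$ embeds piecewise linearly in $\R^{N+4}$.
\end{theorem}

The inequality $pN\ge(p+1)d$ is the $p$-primary metastable range. On setting $p=2$, the hypothesis on homology disappears and the classical range is recovered up to a constant. For fixed $p$ and large $d$, the $p$-level of the manifolds in Theorem~\ref{A} lies in the $p$-primary range (Corollary~\ref{lower}), so that $\level_p(M)\le E_\PL(M)\le\level_p(M)+4$.

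For immersions we can go one term further. Let $\alpha(n)$ be the sum of the digits of $n$ in base $p$.

\begin{theorem}\label{C}
Fix an odd prime $p$. There is a set of integers $n$ of density one with the following property. If $M$ is as in Theorem~\ref{A}, with $d=2n+1$ and $p^2\nmid|\pi|$, then $I_\TOP(M)$ and $I_\PL(M)$ both equal
\[
\frac{pd-2(p+1)\alpha(n)}{p-1}+O(\log\log n).
\]
In particular they equal $\frac{p}{p-1}d-(p+1+o(1))\log_pd$ for almost all odd $d$.
\end{theorem}

Some words on the origin of the methods. Rees~\cite{Re} already combined localization with Browder's embedding theorem. We add an analysis of the first unstable layer at an odd prime. It uses the $p$-fold version of the geometric Hopf invariant of Crabb and Ranicki~\cite{CR}, and the view of desuspensions as diagonals due to Klein~\cite{Kl} and Heuts~\cite{He}. Our lower bound is modelled on Davis' nonimmersion theorem~\cite{Da}, which showed that height two is the place to look. Minowa~\cite{Mi} has recently carried Davis' method over to the topological complexity of lens spaces. The obstruction there is a different one, and so is the calculation.

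Section~\ref{proof} proves Theorem~\ref{B}. Section~\ref{lens} gives the lower bound and completes the proof of Theorem~\ref{A}. Section~\ref{imm}, which is not needed for those two results, proves Theorem~\ref{C}.

\section{Main proof}\label{proof}

The proof of Theorem~\ref{B} has three ingredients. The first is a classical reduction to homotopy theory.

\begin{theorem}\label{surgery}
Let $M$ be a closed connected PL $d$-manifold, and let $\eta$ be a fibration over $M$ with fibre $S^{r-1}$, $r\ge3$.
\begin{itemize}
\item[(a)] If $\eta$ is stably fibre homotopy equivalent to the normal fibration of $M$, then $I_\PL(M)\le d+r$.
\item[(b)] If there is a map of degree one from $S^{d+r}$ to the Thom space of $\eta$, then $E_\PL(M)\le d+r+1$.
\end{itemize}
\end{theorem}

Part (a) is the immersion theorem of~\cite{HP} combined with the equivalence $G_r/\widetilde{PL}_r\simeq G/PL$ of~\cite{RS}. In (b), Browder's construction~\cite{Br} gives a Poincar\'e embedding in $S^{d+r+1}$ whose complement is the cone of the given map. It is realized by the Browder--Casson--Sullivan--Wall theorem~\cite[\S11]{Wa}.

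So we must desuspend first the normal fibration and then its Pontryagin--Thom class. The second ingredient is a Hopf invariant that controls both steps. Until the end of Proposition~\ref{diag}, everything is localized at an arbitrary odd prime $p$. All limits and colimits are homotopy limits and colimits.

For a spectrum $E$, put $D_rE=(E^{\wedge r})_{h\Sigma_r}$. The genuine $C_p$-spectrum $E^{\wedge p}$ has geometric fixed points $E$~\cite{HHR}. Push out the cofibre sequence $(E^{\wedge p})_{hC_p}\to(E^{\wedge p})^{C_p}\to E$ along $(E^{\wedge p})_{hC_p}\to D_pE$ to get a natural cofibre sequence
\[
D_pE\longrightarrow\Gamma E\longrightarrow E .
\]
A \emph{diagonal} on $E$ is a section of $\Gamma E\to E$. The diagonal map of a pointed space $X$ gives one, $\delta_X$, on $\Sigma^\infty X$. Taking $p$-th smash powers gives a nonlinear section $\mathcal P\colon\Omega^\infty E\to\Omega^\infty\Gamma E$, with $\mathcal P(y)=\Gamma(y)\circ\delta_{S^i}$ for $y\colon S^i\to E$. The difference $\mathcal P-\delta_X$ lifts to a natural map
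\[
h\colon QX\longrightarrow\Omega^\infty D_pX,
\]
which is naturally null on $X\subset QX$. Let $F(X)$ be the fibre of $h$, so that there is a natural map $X\to F(X)$. For $y\in\pi^s_i(X)$ we have
\begin{equation}\label{hzero}
h(y)=0\iff \mathcal P(y)=\delta_X\circ y\ \text{ in }\pi_i\Gamma\Sigma^\infty X .
\end{equation}
Smashing with the diagonal of $S^1$ shows that this condition is preserved by suspension of $X$.

\begin{lemma}\label{EHP}
For odd $k\ge3$, the map $S^k\to QS^k$ is $pk$-connected, and $S^k\to F(S^k)$ is $((p+1)k-1)$-connected.
\end{lemma}

\begin{proof}
Use Snaith's splitting $\Sigma^\infty QX\simeq\bigvee_rD_rX$. We claim that the adjoint of $h$ restricts to an equivalence on the summand $D_pX$. This can be checked on the $p$-th Goodwillie derivative~\cite{Go}, which is a sphere. For $X=X_1\vee\dots\vee X_p$, consider the composite
\[
X_1\times\dots\times X_p\xrightarrow{\ +\ }QX\xrightarrow{\ h\ }\Omega^\infty D_pX\longrightarrow Q(X_1\wedge\dots\wedge X_p).
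\]
Here $\delta_X$ contributes nothing, and $\mathcal P$ contributes the collapse map once for each coset of $C_p$ in $\Sigma_p$. As $(p-1)!$ is a unit, the claim follows.

For odd $k$ the group $\Sigma_r$ acts on the homology of $S^{rk}$ by the sign. So $D_rS^k$ is contractible for $1<r<p$, and $D_pS^k$ is $pk$-connected. This gives the first assertion. It also shows that $QS^k/S^k\to\Omega^\infty D_pS^k$ is $(p+1)k$-connected. By Blakers--Massey, $\pi_i(QS^k,S^k)\to\pi_iD_pS^k$ is then bijective for $i<(p+1)k$ and onto for $i=(p+1)k$. This is the second assertion.
\end{proof}

For a general space there are further obstructions, coming from Whitehead products. Two suspensions remove them.

\begin{proposition}\label{desusp}
Let $X$ be a finite $(k-1)$-connected complex, $k\ge3$, and let $y\in\pi_i^s(X)$.
\begin{itemize}
\item[(a)] If $i\le pk$, then $y$ comes from $\pi_{i+1}(\Sigma X)$.
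\item[(b)] If $i\le(p+1)k$ and $h(y)=0$, then $y$ comes from $\pi_{i+2}(\Sigma^2X)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $P_r$ be the Goodwillie tower of the identity. Its layers are $\Omega^\infty L_r(Y)$, where $L_r(Y)=(\partial_r\wedge Y^{\wedge r})_{h\Sigma_r}$ and $\partial_r$ is a wedge of $(1-r)$-spheres~\cite{AM}. Put $Y=\Sigma X$. By the connectivity of the layers, $\pi_{i+1}Y\to\pi_{i+1}P_{p-1}Y$ is onto in case (a), and $\pi_{i+2}\Sigma Y\to\pi_{i+2}P_p\Sigma Y$ is onto in case (b).

Let $l$ be a primitive root mod $p$, and let $\psi\colon Y\to Y$ have degree $l$ on the suspension coordinate. For $r<p$ the spectrum $L_r(Y)$ is a natural retract of $\partial_r\wedge Y^{\wedge r}$, so $\psi$ acts on its homotopy by $l^r$. Suppose $1<r<p$ and $y$ lifts to $y'\in\pi_{i+1}P_{r-1}Y$. Then $(\psi-l^r)y'$ lifts to $P_rY$, and it covers the unit multiple $(l-l^r)y$. By induction $y$ lifts to $P_{p-1}Y$. This proves (a).

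For (b), let $o\in\pi_iL_p(Y)$ be the obstruction to lifting further to $P_pY$. On $p$-th derivatives, $Y\to F(Y)$ induces a $\Sigma_p$-map $\varphi\colon\partial_p\to S^{-1}$; call its fibre $\Phi$. The image of $o$ in $\pi_i\Sigma^{-1}D_pY$ is the Hopf invariant of the suspension of $y$, which is zero. So $o$ comes from $(\Phi\wedge Y^{\wedge p})_{h\Sigma_p}$, and by transfer from $(\Phi\wedge Y^{\wedge p})_{hC_p}$. The map $Y\to\Omega\Sigma Y$ acts on $p$-th layers by smashing with $S^0\to S^{\rb}$. It therefore suffices to show that
\begin{equation}\label{null}
\Phi\longrightarrow\Phi\wedge S^{\rb}
\end{equation}
is null as a map of spectra with $C_p$-action. All groups are finitely generated, so we may complete at $p$.

By~\cite{AM}, $\partial_p$ is dual to $K=\Sigma(S^0*\Pi)$, where $\Pi$ is the $(p-3)$-dimensional complex of nontrivial proper partitions of a set of $p$ elements. The group $C_p$ acts freely on $\Pi$, so $K^{C_p}=S^1$. Let $\varphi_0\colon\partial_p\to S^{-1}$ be dual to $S^1\subset K$. Homotopy classes of $C_p$-maps $\partial_p\to S^{-1}$ form the group $\pi_1K^{hC_p}$. Since $K$ is simply connected,
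\[
\pi_1K^{hC_p}\cong\pi_1K^{tC_p}\cong\pi_1(S^1)^{tC_p}\cong\Z_p ,
\]
the last step being the Segal conjecture for $C_p$~\cite{AGM}. Hence $\varphi=u\varphi_0$ with $u\in\Z_p$.

For large odd $j$ we have $L_r(S^j)=0$ when $1<r<p$~\cite{AM}. By Lemma~\ref{EHP}, $L_p(S^j)\to\Sigma^{-1}D_pS^j$ is then an equivalence in a range containing the first nonzero mod $p$ homology group of the target, which is in degree $pj+p-3$. Thus $u$ is a unit, and $\Phi$ is dual to $K/S^1=\Sigma^2\Pi_+$. For dimensional reasons there is a $C_p$-map $\Pi\to S(\rb)$, and it provides a null-homotopy of~(\ref{null}).
\end{proof}

The third ingredient relates diagonals to the deleted product. Let $M$ be a closed smooth manifold, and let $\nu=\R^N-TM$. Write $S^\nu$ for the associated family of sphere spectra over $M$, $T=\colim_MS^\nu$ for the Thom spectrum, and $y\colon S^N\to T$ for the Pontryagin--Thom class. A fibrewise diagonal $s\colon S^\nu\to\Gamma S^\nu$ induces a diagonal $s_T\colon T\to\colim_M\Gamma S^\nu\to\Gamma T$.

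\begin{proposition}\label{diag}
\begin{itemize}
\item[(a)] If the stable cohomotopy Euler class of $N\rb$ vanishes on $S(TM\otimes\rb)/C_p$, then $S^\nu$ has a fibrewise diagonal.
\item[(b)] If $\level_p(M)\le N$, then $S^\nu$ has a fibrewise diagonal $s$ with $s_T\circ y=\mathcal P(y)$.
\end{itemize}
\end{proposition}

\begin{proof}
In (a), the hypothesis extends $S^0\to S^{N\rb}$ to a stable fibrewise $C_p$-map $S^{TM\otimes\rb}\to S^{N\rb}$. This is the same as a fibrewise $C_p$-map $S^\nu\to S^{\nu\otimes\rho}=(S^\nu)^{\wedge p}$, and it is the identity on geometric fixed points.

For (b), map the cofibre sequence $(M^p-\Delta)_+\to M^p_+\to M^{TM\otimes\rb}$ into $S^{N\rho}$. Equivariant Atiyah duality turns the result into a fibre sequence of $C_p$-spectra
\[
M^{\nu\otimes\rho}\longrightarrow T^{\wedge p}\longrightarrow\operatorname{Map}\big((M^p-\Delta)_+,S^{N\rho}\big),
\]
whose first map is induced by the diagonal of $M$. The composite of $S^N\to S^{N\rho}$ with $y^{\wedge p}$ maps on the right to the Euler class of $N\rb$ over $M^p-\Delta$, which is zero by hypothesis. So it lifts to a class
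\[
z\in\pi_N(M^{\nu\otimes\rho})^{C_p}=\pi_N\colim_M\big((S^\nu)^{\wedge p}\big)^{C_p}.
\]
Let $\bar z$ be its image in $\pi_N\colim_M\Gamma S^\nu$. This maps to $\mathcal P(y)$ in $\pi_N\Gamma T$, and so to $y$ in $\pi_NT$.

For any family $\mathcal E$ of spectra over $M$, Poincar\'e duality says that $s\mapsto(\colim s)\circ y$ is a bijection from homotopy classes of fibrewise maps $S^\nu\to\mathcal E$ to $\pi_N\colim_M\mathcal E$. Let $s\colon S^\nu\to\Gamma S^\nu$ correspond to $\bar z$. Its projection to $S^\nu$ corresponds to $y$, so is homotopic to the identity. Thus $s$ is a diagonal, and $s_T\circ y=\mathcal P(y)$.
\end{proof}

We now return to integral spaces. Diagonals are still understood $p$-locally.

\begin{proposition}\label{fib}
Let $M$ be as in Theorem~\ref{B}. Suppose that $k=N-d\ge3$ is odd, $d\le pk$, and $S^\nu$ has a fibrewise diagonal $s$. Then there is a fibration $\xi$ of pointed $k$-spheres over $M$, with an equivalence $\Sigma^\infty\xi\simeq S^\nu$, such that $\delta_\xi\simeq s$ and such that $\xi$ is $q$-locally trivial for all primes $q<p$.
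\end{proposition}

\begin{proof}
We must lift the classifying map of $S^\nu$ along $B\mathrm{Aut}_*(S^k)\to B\mathrm{Aut}(\Sigma^\infty S^k)$. The fibre is simply connected, and its homotopy groups $\pi_{k+i}(QS^k,S^k)$ are finite because $k$ is odd. So the lift can be chosen independently at each prime $q$.

For $q>p$, the $q$-local fibre is $(q-1)k$-connected by Lemma~\ref{EHP}, and a lift exists.

For $q<p$, note first that $M$ is orientable, being a mod $2$ homology sphere. The collapse $M\to S^d$ is a $q$-local homology equivalence, so $S^\nu_{(q)}$ is pulled back from $S^d$. The classifying element is the attaching map of the top cell of $T_{(q)}$, and $y$ shows that it vanishes. We choose the trivial lift.

For $q=p$, let $\mathcal D$ be the space of $p$-local spectra equivalent to $S^k$ and equipped with a diagonal. The diagonals on $S^k$ form a torsor under the connected space $\Omega^{\infty+k}D_pS^k$, so $\mathcal D$ is connected. A loop in $\mathcal D$ at $(S^k,\delta)$ is a stable equivalence $f$ with a homotopy $\Gamma(f)\delta\simeq\delta f$ over $f$, that is, with a null-homotopy of $h(f)$. Hence the loop map of $B\mathrm{Aut}_*(S^k_{(p)})\to\mathcal D$ is the restriction of $\Omega^kS^k_{(p)}\to\Omega^kF(S^k)$ to the components of unit degree. By Lemma~\ref{EHP}, $B\mathrm{Aut}_*(S^k_{(p)})\to\mathcal D$ is $pk$-connected. The map $M\to\mathcal D$ given by $(S^\nu,s)$ therefore lifts.
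\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
After adding $1$ to $N$ if necessary, $k=N-d\ge3$ is odd, and it is enough to embed $M$ in $\R^{N+3}$. The range hypothesis says that $d\le pk$, or $N\le(p+1)k$. Take $s$ from Proposition~\ref{diag}(b), and $\xi$ from Proposition~\ref{fib}. Let $X$ be the total space of $\xi$ modulo its section, so that $\Sigma^\infty X\simeq T$.

We claim that for each prime $q$ some map $S^{N+2}\to\Sigma^2X$ has degree prime to $q$. For $q<p$ this holds because $X\simeq S^k\vee S^N$ at $q$. For $q>p$, apply Proposition~\ref{desusp}(a) to $y$ at the prime $q$. For $q=p$ we have $\delta_X\circ y=s_T\circ y=\mathcal P(y)$, so~(\ref{hzero}) and Proposition~\ref{desusp}(b) apply.

The degrees that occur form a subgroup of $\Z$, so $1$ occurs. Finally, $\Sigma^2X$ is the Thom space of the fibrewise suspension of $\xi$, which has fibre $S^{k+1}$. Apply Theorem~\ref{surgery}(b) with $r=k+2$.
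\end{proof}

\section{Lens spaces}\label{lens}

From now on $M$ and $p$ are as in Theorem~\ref{A}, and $d=2n+1$. We begin with the substitute for axial maps. Let $G=C_p\times C_p$, with characters $\lambda$ and $\mu$ given by the two projections, and let $G$ act on $\rb$ through the second factor. Put
\[
\theta=2\rb=\bigoplus_{i=1}^{p-1}\mu^i,\qquad
\gamma=\lambda\otimes_\R\rb=\bigoplus_{i=1}^{p-1}\lambda\mu^i,\qquad
S_n=S((n+1)\lambda)\times S((n+1)\gamma).
\]
The action of $G$ on $S_n$ is free.

\begin{lemma}\label{axial}
If $I_\TOP(M)<2K$ or $\level_p(M)<2K$, there is a $G$-map $S_n\to S(K\theta)$.
\end{lemma}

\begin{proof}
Either hypothesis gives a $C_p$-map $S(TM\otimes\rb)\to S((2K-1)\rb)$, by passing to a small sphere bundle around $\Delta$. A subgroup of $\pi$ of order $p$ gives a covering $L=S(V)/C_p\to M$, with $V=\bigoplus_{j=0}^n\lambda^{a_j}$ and all $a_j$ prime to $p$. The bundle $TL\oplus\R$ is associated to $V$. Pulling back to $L$ and joining with the identity of $S(\rb)$ gives a $G$-map $S(V)\times S(V\otimes_\R\rb)\to S(K\theta)$. Coordinatewise power maps give $G$-maps in both directions between its source and $S_n$.
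\end{proof}

\begin{proposition}\label{cong}
Suppose there is a $G$-map $S_n\to S(K\theta)$. Then $p^{l+1}$ divides $\binom{i+j}{i}$ for all $i,j,l\ge0$ such that
\[
i+j=K+l,\qquad (p-1)(i+l)\le n,\qquad j+(p-1)l\le n .
\]
\end{proposition}

\begin{proof}
Let $E$ be Morava $E$-theory of height two, with a $p$-typical coordinate. Let $x$, $t$, $g\in E^0(BG)$ be the Euler classes of $\lambda$, $\mu$, $\gamma$. Since $E^1(BG)=0$, two Gysin sequences show that the kernel of $E^0(BG)\to E^0(S_n/G)$ is $(x^{n+1},g^{n+1})$. The Euler class of $\theta$ is a unit times $t^{p-1}$, so
\begin{equation}\label{ideal}
t^{(p-1)K}\in(x^{n+1},g^{n+1}).
\end{equation}

Pass to Drinfeld's ring $\Lambda$ of level $p$ structures, a quotient of $E^0(BG)$. By~\cite[\S4]{Dr}, it is a regular local ring of dimension two with maximal ideal $\mathfrak m=(x,t)$. Moreover $\prod_{a,b}\big(z-([a]x+_F[b]t)\big)$, with $0\le a,b<p$, divides $[p](z)$ in $\Lambda[[z]]$. The quotient is a unit, since both series have Weierstrass degree $p^2$. Comparing linear terms gives
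\begin{equation}\label{p}
p=\text{unit}\cdot(x\,t\,g)^{p-1}.
\end{equation}

The formal group law is additive below degree $p$, and $p\in\mathfrak m^{p^2-1}$. So $g\equiv x^{p-1}-t^{p-1}$ mod $\mathfrak m^{2p-2}$. Also $\mathfrak m^{2p-3}\subset(x^{p-1},g)$, as one sees on the associated graded ring. Hence $t^{p-1}=u_1x^{p-1}+u_2g$ for units $u_1,u_2$. Put $A=\lfloor n/(p-1)\rfloor$, and define
\[
\phi\colon R=\Z_{(p)}[X,Y]/(X^{A+1},Y^{n+1})\longrightarrow\Lambda/(x^{n+1},g^{n+1})
\]
by $X\mapsto u_1x^{p-1}$ and $Y\mapsto u_2g$. The initial forms of $x$ and $g$ are a regular sequence. So the monomial basis of $R$ maps to linearly independent elements of the associated graded ring of the target. It follows that a homogeneous element $r$ of $\ker\phi$ is divisible by $p$.

By~(\ref{p}), $\phi$ sends $\Theta=XY^{p-1}(X+Y)$ to a unit times $p$. So $\Theta\,r/p$ is again a homogeneous element of $\ker\phi$. By~(\ref{ideal}) we may start with $r=(X+Y)^K$, and induction gives
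\[
\Theta^lr=X^lY^{(p-1)l}(X+Y)^{K+l}\in p^{l+1}R\qquad\text{for all }l\ge0 .
\]
Now read off the coefficient of $X^{i+l}Y^{j+(p-1)l}$.
\end{proof}

\begin{corollary}\label{lower}
Let $i\ge1$ and $l=\alpha((p-1)i)/(p-1)$. If $(p-1)(i+l)\le n$, then $I_\TOP(M)$ and $\level_p(M)$ are at least $2(pi-l)$.
\end{corollary}

\begin{proof}
By Legendre's formula, $\binom{pi}{i}$ has $p$-adic valuation exactly $l$. Use Proposition~\ref{cong} with $j=(p-1)i$ and $K=pi-l$, and then Lemma~\ref{axial}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $b=\lfloor\log_pn\rfloor+1$ and $i=\lfloor n/(p-1)\rfloor-b$. If $i\ge1$, then $l\le b$ in Corollary~\ref{lower}, so
\[
I_\TOP(M)\ge2p\Big\lfloor\frac n{p-1}\Big\rfloor-2(p+1)b\ge\frac{pd}{p-1}-2p-2(p+1)b .
\]
If $i\le0$ the same holds trivially. This gives the lower bound.

Let $N=\lceil pd/(p-1)\rceil$. The open manifold $(M^p-\Delta)/C_p$ has the homotopy type of a complex of dimension at most $pd-1\le\dim S(N\rb)$. So $\level_p(M)\le N$. Since $M$ is a mod $q$ homology sphere for each $q\nmid|\pi|$, Theorem~\ref{B} gives the upper bound.
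\end{proof}

\begin{examples}\label{ex}
For $n=(p-1)p^r$, take $l=0$, $i=p^r-1$ and $j=n$ in Proposition~\ref{cong}. The binomial coefficient is prime to $p$, so
\[
2p^{r+1}-2\le E_\TOP(M)\le E_\PL(M)\le2p^{r+1}+6 .
\]
Thus the upper bound of Theorem~\ref{A} is sharp up to a constant in infinitely many dimensions.

The smooth problem has a different answer already to first order. Let $p\ge5$ and $n=2p^r$. The normal Pontryagin class $\bar p_{n/2}$ of the standard lens space $L^{2n+1}(p)$ is $\pm\binom{3p^r}{p^r}x^n=\pm3x^n\ne0$. So this manifold has no smooth immersion in $\R^{3n}$, while it embeds piecewise linearly in dimension at most $5n/2+7$.
\end{examples}

\section{The second term for immersions}\label{imm}

Let $e(n,K)$ be the $p$-local stable cohomotopy Euler class of $K\theta$ on the closed manifold $Z_n=S_n/G$. We show that, for almost all $n$, it vanishes nearly as soon as Proposition~\ref{cong} allows. Subsection~\ref{filt} bounds its Adams filtration from below, and Subsection~\ref{van} supplies a vanishing line. Write $H=H\mathbb F_p$.

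\subsection{Adams filtration of Euler classes}\label{filt}

Let $c(i,j,l)=\big(\alpha(i)+\alpha(j)+\alpha(l)-\alpha(i+j+l)\big)/(p-1)$. This is the $p$-adic valuation of the trinomial coefficient.

\begin{proposition}\label{AF}
The Adams filtration of $e(n,K)$ is at least
\[
w=\min\{\,l+c(i,j,l)\ :\ i+j+l=K,\ (p-1)i\le n,\ j\le n\,\}.
\]
\end{proposition}

Put $\beta=(p-1)\lambda$. In mod $p$ cohomology, the Euler class of $\theta$ is the difference of those of $\gamma$ and $\beta$. The proof lifts the expansion of its $K$-th power to cohomotopy, with a third term accounting for the error. It uses the filtered form of the Adams resolution (compare~\cite{Ps}).

\begin{proof}
For a virtual representation $\eta$, let $C(\eta;E)$ be the spectrum of sections of $S^\eta\wedge E$ over $BG$, and put
\[
\mathcal F^s(\eta)=\Tot\ \tau_{\ge s}\,C(\eta;H^{\wedge(\bullet+1)}).
\]
Then $\pi_0\mathcal F^0(\eta)$ is $p$-complete twisted cohomotopy. A class coming from $\pi_0\mathcal F^s(\eta)$ vanishes in $\Tot_{s-1}$, so it has Adams filtration at least $s$ on any finite complex over $BG$. Define a contravariant diagram on the poset $\N^3$ by
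\[
P_K(i,j,s)=\mathcal F^s(K\theta-i\beta-j\gamma).
\]
The maps in the first two directions are multiplication by Euler classes.

There are products $P_K(v)\wedge P_{K'}(v')\to P_{K+K'}(v+v')$, natural in $v$ and $v'$. For naturality one needs an equivalence between $\C^i\oplus\C^{i'}$ and $\C^{i+i'}$ as homotopy coherent diagrams of Hermitian spaces and isometric embeddings, indexed by $\N^2$. Construct it over the vertices, edges and squares of the grid. The obstruction on an $r$-cube lies in $\pi_{r-1}$ of a $2r$-connected Stiefel manifold, so it vanishes.

For an upward closed set $U\subset\N^3$, put $P_K[U]=\colim_UP_K$. This is a finite colimit, since the intersection of $U$ with a large box is cofinal. Say that $U$ \emph{supports} $K$ if the Euler class of $K\theta$ lifts from $\pi_0P_K(0,0,0)$ to $\pi_0P_K[U]$. We establish three rules.
\begin{itemize}
\item[(1)] $\N^3-\{0\}$ supports $1$.
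\item[(2)] If $U$ supports $K$ and $U'$ supports $K'$, then $U+U'$ supports $K+K'$.
\item[(3)] Let $U$ support $K$. Put $V=U+\dots+U$ ($p$ terms) and $V_0=\{pv:v\in U\}+\N^3$. Then $V_0\cup(V+\epsilon)$ supports $pK$, where $\epsilon=(0,0,1)$.
\end{itemize}

For (1), the cofibre of $P_1[\N^3-\{0\}]\to P_1(0,0,0)$ is the total cofibre of the unit cube. The Euler classes $x^{p-1}$ of $\beta$ and $g=x^{p-1}-t^{p-1}$ of $\gamma$ form a regular sequence on $H^*(BG)$. So this cofibre is the totalization of a cosimplicial abelian group with zeroth term $H^{2p-2}(BG)/(x^{p-1},g)$. Its $\pi_0$ injects into that term, where the Euler class $-t^{p-1}$ of $\theta$ is zero.

Rule (2) follows by taking products.

For (3), put $\bar P_K(v)=P_K(v)/P_K(v+\epsilon)$. This diagram and its products are obtained, by a lax symmetric monoidal functor, from the cosimplicial graded $\mathbb F_p$-vector spaces $\pi_*C(K\theta-i\beta-j\gamma;H^{\wedge(\bullet+1)})$. These form a commutative algebra in the ordinary graded sense, because unitary groups are connected. Hence $\bar P$ is a diagram of $H$-modules, and its product is part of an $E_\infty$-structure.

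Let $\mathcal Q$ be the cofibre of $\colim_{v\in U}\bar P_K(v)^{\wedge p}\to\bar P_K[U]^{\wedge p}$. By the preceding paragraph, the $p$-fold product induces a map
\begin{equation}\label{prod}
\mathcal Q_{hC_p}\longrightarrow\bar P_{pK}[V]/\bar P_{pK}[V_0].
\end{equation}
The functor $E\mapsto(E^{\wedge p})^{tC_p}$ is exact~\cite[III.1.1]{NS}, so $\mathcal Q^{tC_p}=0$. Let $u\in\pi_0P_K[U]$ lift the Euler class. The image of $u^{\wedge p}$ in $\pi_0\mathcal Q$ comes from $\mathcal Q^{hC_p}$, and hence is a transfer from $\mathcal Q_{hC_p}$. Transfer followed by projection induces multiplication by $p$ in homology. So the image of $u^{\wedge p}$ in $\pi_0\mathcal Q_{hC_p}$ has zero mod $p$ Hurewicz image. It is therefore killed by~(\ref{prod}), whose target is an $H$-module.

That target is the cofibre of
\[
P_{pK}[V_0]\cup_{P_{pK}[V_0+\epsilon]}P_{pK}[V+\epsilon]\longrightarrow P_{pK}[V].
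\]
So $u^p$ lifts to this pushout, which maps to $P_{pK}[V_0\cup(V+\epsilon)]$. This proves (3).

Let $U_K$ be the upward closure of the points $(i,j,l+c(i,j,l))$ with $i+j+l=K$. By (1), $U_1$ supports $1$. Since $\alpha$ is subadditive and $\alpha(pi)=\alpha(i)$, rule (3) shows inductively that $U_{p^r}$ supports $p^r$. Likewise $U_K+U_{K'}\subset U_{K+K'}$ when $K$ and $K'$ add without carries. By (2), $U_K$ supports $K$ for every $K$.

Now restrict to $Z_n$. There $i\beta$ has a nowhere zero section once $(p-1)i>n$, and $j\gamma$ has one once $j>n$. So the map from the diagram $S^{-i\beta-j\gamma}$ to the constant diagram $S^0$ factors through the diagram that is $S^0$ on the box $(p-1)i\le n$, $j\le n$, and zero elsewhere. Every point of $U_K$ over this box has $s\ge w$. Hence $e(n,K)$ lifts to the version of $\mathcal F^w(K\theta)$ formed over $Z_n$.
\end{proof}

\subsection{A vanishing line}\label{van}

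Put $\omega=\lambda\oplus\gamma\oplus\theta$. Then $\omega^G=0$, while each proper subgroup of $G$ fixes a nonzero vector of $\omega$. Spectra are $p$-local in this subsection.

\begin{proposition}\label{line}
There is an integer $c_0$, depending only on $p$, with the following property. Let $\eta$ be a virtual representation of $G$ of real dimension $-m$. Then every class in $\pi_0BG^\eta$ of Adams filtration at least $m/(2p^2-2)+c_0$ maps to zero in $\pi_0BG^{\eta+c_0\omega}$.
\end{proposition}

Call a spectrum \emph{acyclic} if it is bounded below, of finite type, and its mod $p$ cohomology has zero homology with respect to both Milnor operations $Q_0$ and $Q_1$. The proposition follows at once from the next two lemmas.

\begin{lemma}
There is $c_1$ such that, for every connective acyclic $E$, all classes in $\pi_iE$ of Adams filtration at least $i/(2p^2-2)+c_1$ vanish.
\end{lemma}

\begin{proof}
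We use the genericity argument of~\cite{HPS}, uniformly in $E$. Let $I$ be the fibre of $S^0\to H$. Call a finite spectrum $J$ \emph{good} if there are $r$ and $b$ such that
\[
\pi_i(I^{\wedge(s+r)}\wedge J\wedge E)\longrightarrow\pi_i(I^{\wedge s}\wedge J\wedge E)
\]
is zero for all connective acyclic $E$ and all $s\ge\max(0,\,i/(2p^2-2)+b)$. By exactness, the good spectra form a thick subcategory.

Let $J$ be the symmetric summand of the $(p-1)$-st smash power of the cone on $\alpha_1\in\pi^s_{2p-3}$. Its cohomology is free over $\mathbb F_p[P^1]/(P^1)^p$. So $H^*(J\wedge E)$ is free over that algebra, and also over the exterior algebras on $Q_0$ and on $Q_1$. For connective modules with these three properties, Miller and Wilkerson~\cite{MW} prove that $\operatorname{Ext}^{s,t}=0$ for $t<(2p^2-1)s-b'$, with $b'$ independent of the module. By the derived exact couple, in the range above this line the image of the displayed map for $r=1$ consists of classes of infinite filtration. These are zero, so $J$ is good.

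As $J$ is rationally nontrivial, the thick subcategory theorem~\cite{HS} shows that $S^0$ is good.
\end{proof}

The next construction is due to Kuhn and Lloyd~\cite{KL}, following Jeff Smith. We need to keep track of its Borel cohomology.

\begin{lemma}
For some $c_2$, the map $S^0\to S^{c_2\omega}$ factors through a compact $G$-spectrum $W'$ such that $(W'\wedge S^\eta)_{hG}$ is acyclic for every virtual representation $\eta$.
\end{lemma}

\begin{proof}
Let $\mathbb L$ be the quotient of the sphere $S(\C[G])$ by the $p$-th roots of unity. The set $\mathbb L^G$ consists of $p^2$ circles, and $H^*\mathbb L=\Lambda[u]\otimes\mathbb F_p[z]/z^{p^2}$ with $Q_0u=z$ and $Q_1u=z^p$. Write $(a|b)$ for even dimension $a$ and odd dimension $b$. The $Q_0$-homology of $H^*\mathbb L$, its $Q_1$-homology, and the rational homology of $\mathbb L^G$ have dimensions $(1|1)$, $(p|p)$ and $(p^2|p^2)$.

Consider the partition with parts $j(p-1)$ for $1\le j\le p+2$, and let $k$ be its size. None of its hook lengths is divisible by $p$, so its Young symmetrizer gives an idempotent $\varepsilon\in\Z_{(p)}[\Sigma_k]$. For a graded vector space $V$ of dimension $(a|b)$, we have $\varepsilon V^{\otimes k}\ne0$ exactly when the $(a+1)$-st largest part is at most $b$. This is the hook theorem~\cite{BR} over $\mathbb Q$, and it follows over $\mathbb F_p$ by lifting $V$. Since $2(p-1)>p$, the functor $\varepsilon(-)^{\otimes k}$ kills the first two spaces above, but not the third.

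Put $W=\varepsilon(\Sigma^\infty\mathbb L_+)^{\wedge k}$. Its geometric fixed points $\Phi^GW$ are a nonzero retract of a finite wedge of spheres, so they have some $S^j$ as a retract. For compact $G$-spectra $A$ and $B$ we have $[\Phi^GA,\Phi^GB]=\colim_c[A,B\wedge S^{c\omega}]^G$. So for suitable $c\le c_2$ the map $S^0\to S^{c_2\omega}$ factors through $W'=\Sigma^{-j}W\wedge S^{c\omega}$.

The classes $u$ and $z$ extend over $\mathbb L_{hG}$, so Leray--Hirsch applies to $(\mathbb L^k)_{hG}\to BG$. Filter $H^*(W'\wedge S^\eta)_{hG}$ by its multiples of the ideals $H^{\ge i}(BG)$. This filtration is finite in each degree and is preserved by $Q_0$ and $Q_1$. Its quotients are sums of shifts of $\varepsilon(H^*\mathbb L)^{\otimes k}$. By the K\"unneth formula these have no $Q_0$- or $Q_1$-homology.
\end{proof}

\subsection{Counting digits}

\begin{proof}[Proof of Theorem~\ref{C}]
All implied constants depend only on $p$. Put $A=\lfloor n/(p-1)\rfloor$ and $r=\lceil3\log_p\log n\rceil$. Call $n$ \emph{regular} if neither $n$ nor $A$ is within $(\log n)^2$ of a multiple of $p^r$. The regular integers have density one. For large regular $n$, changing $n$ or $A$ by $O(\log n)$ affects only the last $r$ digits, and so changes the digit sum by at most $(p-1)r$.

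For the lower bound, take $i=A-\lceil\alpha(n)/(p-1)\rceil-r$ in Corollary~\ref{lower}. By regularity $l\le\alpha(n)/(p-1)+r$. So the corollary applies and gives
\[
I_\TOP(M)\ge\frac{pd-2(p+1)\alpha(n)}{p-1}-O(r).
\]

For the upper bound, let $C$ be a large constant and put
\[
K=\Big\lceil\frac{pn-(p+1)\alpha(n)}{p-1}\Big\rceil+Cr .
\]
Apply Proposition~\ref{AF} to $e(n+c_0,K-c_0)$. Consider a triple $(i,j,l)$ in the minimum. Either $l\ge\alpha(n)/(p-1)$, or else $j=n+O(\log n)$ and both $i$ and $\lfloor(K-c_0)/p\rfloor$ are $A+O(\log n)$. In the second case regularity gives $c(i,j,l)\ge\alpha(n)/(p-1)-3r-1$. So for large $n$ the class $e(n+c_0,K-c_0)$ has Adams filtration at least $\alpha(n)/(p-1)-3r-1$.

By Atiyah duality, $e(n,K)$ lies in $\pi_0Z_n^{\eta}$, where $\eta=K\theta-(n+1)(\lambda\oplus\gamma)+\R^2$. The dimension of $\eta$ is $-m$, with
\[
m=2p(n+1)-2-2(p-1)K=(2p^2-2)\frac{\alpha(n)}{p-1}-2(p-1)Cr+O(1).
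\]
The map $Z_n\to BG$ is $(2n+1)$-connected and $m=O(\log n)$, so $\pi_0Z_n^\eta\to\pi_0BG^\eta$ is injective.

Now $Z_n\subset Z_{n+c_0}$ is the transverse zero set of a section of $c_0(\lambda\oplus\gamma)$. So the image of $e(n,K)$ in $\pi_0BG^\eta$ is obtained from that of $e(n+c_0,K-c_0)$ by applying $BG^{\eta-c_0\omega}\to BG^\eta$. For $C$ large enough, Proposition~\ref{line} shows that $e(n,K)=0$.

Let $L\to M$ be the covering in the proof of Lemma~\ref{axial}. The maps described there show that the Euler class of $2K\rb$ vanishes $p$-locally on $S(TL\otimes\rb)/C_p$. Since $p^2\nmid|\pi|$, the covering has degree prime to $p$. By transfer the class also vanishes on $S(TM\otimes\rb)/C_p$.

Take $N=2K$. Then $k=N-d$ is odd, and $d\le pk$ for large $n$. Propositions~\ref{diag}(a) and~\ref{fib} reduce the normal fibration of $M$ to one with fibre $S^k$. By Theorem~\ref{surgery}(a), $I_\PL(M)\le2K+1$, as required.

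The last assertion of the theorem follows because $\alpha(n)\sim\frac{p-1}2\log_pn$ on a set of density one.
\end{proof}

We have not determined the second term for embeddings. For the manifolds of Theorem~\ref{C}, our results place $\frac p{p-1}d-E_\PL(M)$ between $-5$ and $(p+1+o(1))\log_pd$, and we expect the larger value. By Theorem~\ref{B}, this is now a question about $\level_p(M)$ alone.

\end{document}
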